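\documentclass{elsart}
\usepackage{amsmath, amssymb}

\newcommand{\BB}{\mathbb}
\newcommand{\g}{\mathfrak}
\newcommand{\separate}{\vskip11pt}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\begin{frontmatter}

\title{\bf A Fourier inversion formula for weighted integrals over
regular semisimple orbits of real reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Fourier transform of a regular semisimple orbit of a real reductive
group is a finite sum indexed by fixed points on the flag variety.
In the trace formula for a noncompact quotient the orbits carry Arthur's
weight factor. The Fourier transforms of the resulting
{\em weighted orbital integrals} have been known explicitly only in low rank.

We prove an explicit inversion formula for every real reductive group, every
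Levi subgroup and every Cartan subgroup. It expresses the weighted orbital
integrals of a $K$-finite test function through its weighted characters on a
shifted contour. The contribution of each fixed point is multiplied by a
universal series, which we give in closed form as a sum over folded paths.
In particular, we solve the holonomic system of weighted orbital integrals in
every rank. For spherical functions on a split group we obtain a scalar
formula whose contour is arbitrarily close to the unitary axis.
\end{abstract}

\begin{keyword}
weighted orbital integrals, weighted characters, Fourier inversion,
fixed point formula, real reductive groups, trace formula
\end{keyword}

\end{frontmatter}

\tableofcontents

\section{Introduction}

Let $G$ be a real reductive group. By a formula of Harish-Chandra, the Fourier
transform of a regular semisimple coadjoint orbit, multiplied by the product
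of the positive roots, is locally a finite sum of exponentials.
M.~Libine \cite{L} derived this as a localization formula, with one
exponential for each fixed point on the flag variety. The corresponding
inversion formula for conjugacy classes in $G$ has the same shape. It is due
to R.~Herb \cite{He}; see also \cite{Bo}.

When an arithmetic quotient of $G$ is not compact, the integrals that enter the
trace formula are no longer invariant. They are J.~Arthur's weighted orbital
integrals
$$
J_M(\gamma,f)=\Delta^G(\gamma)\int_{T\backslash G} f(x^{-1}\gamma x)\,v_M(x)\,dx.
$$
Here $M$ is a Levi subgroup containing the Cartan subgroup $T$, the element
$\gamma\in T$ is regular, and $v_M(x)$ is the volume of a polytope. Arthur
proved that their Fourier transforms exist \cite{A4}, and their computation is
among the problems he discusses in \cite{A6}, Section 4. Finite sums of
exponentials no longer suffice. For example, for $SL(2,\BB R)$ the answer
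\cite{AHS} involves the series $\sum_{n\ge1} z^n/(s+n)$.

W.~Hoffmann computed the Fourier transforms for groups of real rank one
\cite{H1} and for groups of rank two (see \cite{H2}, \cite{H4}). In general he
showed that they decompose into standard solutions of a holonomic system, and
he determined some of the coefficients \cite{H3}. According to the report
\cite{H4} on his work with C.~Dietz, the system had been solved for groups of
rank at most three. We know of no later progress in general rank.

We will prove two results, with no restriction on $G$, $M$ or $T$.
Theorem \ref{series} solves the holonomic system. Its standard solution is an
exponential multiplied by the series
$$
\sum \vol(\bar\alpha_1,\dots,\bar\alpha_r)\,
\frac{\gamma^{-(n_1\alpha_1+n_2s_1\alpha_2+\dots+n_rs_1\cdots s_{r-1}\alpha_r)}}
{(\lambda(\check\alpha_1)+n_1)\cdots(\lambda(\check\alpha_r)+n_r)},
$$
taken over the ways of folding a generic ray along $r$ independent affine root
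hyperplanes. Theorem \ref{main} is the inversion formula. One starts from the
known inversion formula for ordinary orbital integrals on $M$, multiplies the
contribution of each fixed point by this series, replaces characters by
weighted characters, and moves the contour far into a chamber. The result is
exactly $J_M(\gamma,f)$. There are no further terms and no undetermined
coefficients.

As an example, we will write out the formula for spherical functions on a split
group.

Our formula differs in form from those of \cite{AHS} and \cite{H1}, which are
integrals over the tempered spectrum. It holds for $K$-finite functions of
compact support. These are dense in the Schwartz space, so the formula
determines the distribution. To read off Arthur's tempered densities
$I_M(\gamma,\tau)$ one must still move the contour back to the unitary axis and
collect residues. We do not carry out this computation for general $K$-types.

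Several ideas in the proofs come from elsewhere. Moving $\gamma$ to infinity
while changing $f$ by a multiplier is the method of Arthur's asymptotic formula
\cite{A5}. We use multipliers that preserve compact support, and this makes the
limit strong enough to determine $J_M(\gamma,f)$. The limit is constructed by a
variant of Harish-Chandra's argument for the constant term. It is analogous to
Bernstein's map for $p$-adic groups \cite{BK}. Inversion by a single integral
over a distant contour is modelled on \cite{BS}. The series was suggested by
the Harish-Chandra series of Heckman and Opdam and by the alcove walk formula
of Ram and Yip \cite{RY}, although our proof uses neither.

\section{Weighted Orbital Integrals and Weighted Characters}

Let $G$ be the group of real points of a connected reductive algebraic group
over $\BB R$. Let $\g g$ be its complexified Lie algebra and $K$ a maximal
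compact subgroup. We fix an invariant form $\langle\,,\rangle$ for which the
Cartan decomposition is orthogonal, negative definite on the Lie algebra of $K$
and positive definite on its complement. For $X$ in this complement we put
$|k\exp X|=|X|$. Then $|xy|\le|x|+|y|$. We denote by ${\mathcal H}(G)$ the
space of left and right $K$-finite functions in $C_c^\infty(G)$.

Let $P=MN$ be a parabolic subgroup, with $M$ stable under the Cartan
involution. Let $\bar P=M\bar N$ be the opposite subgroup, $\g a_M$ the real
Lie algebra of the split component of $M$, and $H_M:M\to\g a_M$ the usual
homomorphism. We write $\delta=e^{2\rho_P\circ H_M}$ for the modular character
of $P$, and normalize measures by $dx=dm\,dn\,dk$ for $x=mnk$, with
$\vol(K)=1$. The letter $Q$ denotes a parabolic subgroup $MN_Q$ with Levi
component $M$. We set $H_Q(nmk)=H_M(m)$ for $n\in N_Q$.

Let $T\subset M$ be the group of real points of a maximal torus, $\g t$ its
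complexified Lie algebra, and $T'$ its set of $G$-regular elements. The complex
Weyl groups of $G$ and $M$ are $W$ and $W_M$. Let $\Sigma_Q$ be the set of
roots of $\g t$ in $N_Q$. For a root $\alpha$, we denote by
$\bar\alpha\in\g a_M$ the orthogonal projection of the coroot $\check\alpha$.
It is zero exactly when $\alpha$ is a root of $M$. Finally, let
$$
T_P^+=\{\gamma\in T';\ |\gamma^\alpha|>1 \text{ for all } \alpha\in\Sigma_P\},
\qquad
\Delta^G(\gamma)=|\det(1-\Ad\gamma)_{\g g/\g t}|^{1/2}.
$$

\separate

We recall the formalism of \cite{A1}, Section 6. A {\em $(G,M)$-family} is a
collection of smooth functions $c_Q(\Lambda)$, defined near $0$ in
$i\g a_M^*$, such that the functions of adjacent chambers agree on the common
wall. It determines the number
$$
c_M=\lim_{\Lambda\to0}\sum_Q c_Q(\Lambda)\theta_Q(\Lambda)^{-1},
$$
where $\theta_Q$ is the product of the simple coroots of $Q$ divided by the
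covolume of the lattice they span. For a Levi subgroup $L\supset M$,
restriction to $i\g a_L^*$ gives a $(G,L)$-family and hence a number $c_L$.

It is convenient to treat all $L$ at once. Let $R$ be the commutative algebra
of $(G,M)$-families modulo the ideal
$\{c;\ (cd)_M=0\text{ for all }d\}$. The class of a family depends only on its
Taylor polynomials of degree $\dim\g a_M$. So $R$ is finite-dimensional, and
the families vanishing at $0$ define a nilpotent ideal $R_+$. A family which
does not depend on $Q$ has the same class as its value at $0$.

For $\alpha\in\Sigma_P$ we define $k_\alpha\in R_+$ by
$$
k_{\alpha,Q}(\Lambda)=\pm\tfrac12\Lambda(\bar\alpha)
\quad\text{if } \pm\alpha\in\Sigma_Q .
$$

\begin{lem} \label{volume}
If $\bar\alpha_1,\dots,\bar\alpha_r$ are linearly dependent, then
$k_{\alpha_1}\cdots k_{\alpha_r}=0$. Otherwise, let $L$ be the Levi subgroup
for which $\g a_L$ is their orthogonal complement in $\g a_M$. Then
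$$
(k_{\alpha_1}\cdots k_{\alpha_r}c)_M=\vol(\bar\alpha_1,\dots,\bar\alpha_r)\,c_L
$$
for every family $c$, where $\vol$ denotes the volume of the parallelepiped.
In particular, $k_{\alpha_1}\cdots k_{\alpha_r}\in R$ depends only on
$\pm\bar\alpha_1\wedge\dots\wedge\bar\alpha_r$, and each $c\mapsto c_L$ is a
linear form on $R$.
\end{lem}

\pf
For $t_i>0$, the family $d=\exp(\sum t_ik_{\alpha_i})$ is the one attached to
the zonotope $\sum t_i[-\bar\alpha_i/2,\bar\alpha_i/2]$. A parabolic subgroup
with Levi component $L\supset M$ determines a face of this zonotope. Its volume
in the direction of $\g a_M\cap\g a_L^\perp$ is
$$
d_M^L=\sum_I \vol(\bar\alpha_i;\,i\in I)\prod_{i\in I}t_i ,
$$
where $I$ runs over the subsets that index a basis of
$\g a_M\cap\g a_L^\perp$. This depends only on $L$, so Corollary 6.5 of
\cite{A1} gives $(dc)_M=\sum_L d_M^Lc_L$. Now compare the coefficients of
$t_1\cdots t_r$.
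\qed

Let $v(x)\in R$ be the class of $v_Q(\Lambda,x)=e^{-\Lambda(H_Q(x))}$. It is
left $M$-invariant and right $K$-invariant. The {\em weighted orbital integral}
is the $R$-valued smooth function
$$
J(\gamma,f)=\Delta^G(\gamma)\int_{T\backslash G}f(x^{-1}\gamma x)v(x)\,dx,
\qquad \gamma\in T'.
$$
Its components $J(\gamma,f)_L$ are Arthur's $J_L(\gamma,f)$. We will compute it
on $T_P^+$. Nothing is lost by this restriction: after a conjugation we may
take $M$ to be the centralizer of the split part of $T$, and then the union of
the sets $T_P^+$ over all $P$ is dense in $T'$.

Let $\sigma$ be an irreducible tempered representation of $M$. For
$\nu\in\g a_M^*\otimes\BB C$ put $\sigma_\nu=\sigma\otimes e^{\nu\circ H_M}$.
We realize the normalized induced representations ${\mathcal I}_Q(\sigma_\nu)$
on spaces of functions on $K$ which do not depend on $\nu$. The standard
intertwining operator
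$A_{Q'|Q}(\sigma_\nu):{\mathcal I}_Q(\sigma_\nu)\to{\mathcal I}_{Q'}(\sigma_\nu)$
is integration over $N_{Q'}\cap\bar N_Q$. For $f\in{\mathcal H}(G)$, the
(unnormalized) {\em weighted character} $\Theta(\sigma_\nu,f)\in R$ is the
class of the family
$$
\tr\bigl(A_{Q|P}(\sigma_\nu)^{-1}A_{Q|P}(\sigma_{\nu+\Lambda})\,
{\mathcal I}_P(\sigma_\nu,f)\bigr).
$$
It is meromorphic in $\nu$, and we extend it linearly to virtual
representations. The component $\Theta(\sigma_\nu,f)_G$ is the ordinary
character of ${\mathcal I}_P(\sigma_\nu)$.

\separate

We identify the center of ${\mathcal U}(\g g)$ with $S(\g t)^W$ by the
Harish-Chandra isomorphism. Let $\omega$ be the element
$\lambda\mapsto\langle\lambda,\lambda\rangle$. For $p\in S(\g t)$, let
$\partial(p)$ be the corresponding invariant differential operator on $T$.
The following equations are due to Arthur (\cite{A3}, Proposition 11.1; see
also \cite{H3}). We recall the proof to fix the normalizations.

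\begin{prop} \label{equations}
There are commuting differential operators $D_z$ on $T'$, $z\in S(\g t)^W$,
with $R$-valued rational coefficients, such that
$J(\gamma,zf)=D_zJ(\gamma,f)$. The coefficients of $D_z-\partial(z)$ take
values in $R_+$. For any positive system, they are power series without
constant term in the $\gamma^{-\alpha}$, $\alpha>0$. Moreover,
\begin{equation} \label{casimir}
D_\omega=\partial(\omega)-\sum_{\alpha\in\Sigma_P}
\langle\alpha,\alpha\rangle\,k_\alpha\,
\frac{\gamma^{-\alpha}}{(1-\gamma^{-\alpha})^2}.
\end{equation}
\end{prop}

\pf
Let $l$ and $r$ denote left and right multiplication in ${\mathcal U}(\g g)$.
The derivatives of $(y,t)\mapsto yty^{-1}$ at $(1,\gamma)$ are described by
Harish-Chandra's map
$$
\Gamma_\gamma(X_1\cdots X_n\otimes p)=
(l_{\Ad(\gamma^{-1})X_1}-r_{X_1})\cdots(l_{\Ad(\gamma^{-1})X_n}-r_{X_n})\,p .
$$
Let $u^-$, $u^+$ and $p$ run over ordered monomials in the negative root
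vectors, the positive root vectors and a basis of $\g t$. For regular $\gamma$
the elements $\Gamma_\gamma(u^-u^+\otimes p)$ form a basis of
${\mathcal U}(\g g)$ compatible with its filtration. Hence
$z=\sum_i a_i(\gamma)\Gamma_\gamma(u_i\otimes p_i)$, with $a_i$ rational and
$u_i=u_i^-u_i^+$ of weight zero. If $u^-$ has weight $-\mu$, then
$\gamma^{-\mu}\Gamma_\gamma(u^-u^+\otimes p)$ is a polynomial in the
$\gamma^{-\alpha}$, $\alpha>0$. The constant terms of these polynomials form a
Poincar\'e-Birkhoff-Witt basis. So $a_i$ is a power series without constant
term whenever $u_i\ne1$.

Let $u$ of weight zero act on $v_Q(\Lambda,yx)$ by differentiation at $y=1$.
Since $v_Q$ transforms on the left by a character of $Q$, the result is
$c_Q(u,\Lambda)v_Q(\Lambda,x)$ for a polynomial $c_Q(u,\Lambda)$. These
polynomials form a $(G,M)$-family $c(u)$, and $c(u_i)\in R_+$ if $u_i\ne1$.
Integration by parts gives $J(\gamma,zf)=D_zJ(\gamma,f)$ with
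$$
D_z=\Delta^G\sum_i a_i\,c(u_i)\,\partial(p_i)\circ(\Delta^G)^{-1}.
$$
The terms with $u_i=1$ add up to $\partial(z)$, by Harish-Chandra's formula for
the radial component. Near a generic point, $J(\cdot,f)$ can be any scalar
function times an invertible element of $R$. Therefore the $D_z$ commute.

Take root vectors with $\langle E_\alpha,E_{-\alpha}\rangle=1$ and put
$u=E_\alpha E_{-\alpha}+E_{-\alpha}E_\alpha$. Then
$\Gamma_\gamma(u\otimes1)\equiv(2-\gamma^\alpha-\gamma^{-\alpha})u$ modulo
$\g t$. Also $c(u)=\langle\alpha,\alpha\rangle k_\alpha$ for
$\alpha\in\Sigma_P$, while $c(u)=0$ for roots of $M$. This gives
(\ref{casimir}).
\qed

\section{The Contribution of a Fixed Point}

In this section we find the joint eigenfunctions of the operators $D_z$. They
take the place of the exponentials in Harish-Chandra's formula.

\separate

Choose a regular $\xi$ in the real span of the roots whose positive system
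contains $\Sigma_P$. We require $\xi(\check\alpha)/\xi(\check\beta)$ to be
irrational for distinct positive roots $\alpha,\beta$. A {\em chain} of length
$r\ge0$ is a sequence $C=((\alpha_1,n_1),\dots,(\alpha_r,n_r))$ of roots
$\alpha_i\in\Sigma_P$ and integers $n_i\ge1$ such that
$\bar\alpha_1,\dots,\bar\alpha_r$ are linearly independent and
$$
\frac{n_1}{\xi(\check\alpha_1)}>\dots>\frac{n_r}{\xi(\check\alpha_r)}.
$$
Writing $s_i$ for the reflection in $\alpha_i$, we put
$$
\kappa_C=\sum_{i=1}^r n_i\,s_1\cdots s_{i-1}\alpha_i,\qquad
k_C=\prod_{i=1}^r k_{\alpha_i},\qquad
q_C(\lambda)=\prod_{i=1}^r(\lambda(\check\alpha_i)+n_i).
$$
For $\lambda\in\g t^*$ we define
\begin{equation} \label{psi}
\psi(\gamma,\lambda)=\sum_C \frac{k_C\,\gamma^{-\kappa_C}}{q_C(\lambda)} .
\end{equation}
The empty chain contributes $1$.

\begin{lem} \label{folding}
The number of chains with a given $\kappa_C$ is bounded. If $C$ has length $r$,
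then $\kappa_C$ is a sum of at least $r$ roots in $\Sigma_P$. For every
$r\ge0$ there is an identity of formal series
\begin{multline} \label{recursion}
\sum_{|C|=r+1}\bigl(\omega(\lambda+\kappa_C)-\omega(\lambda)\bigr)
\frac{k_C\gamma^{-\kappa_C}}{q_C(\lambda)}\\
=\sum_{|C'|=r}\ \sum_{\beta\in\Sigma_P}\ \sum_{m\ge1}
m\langle\beta,\beta\rangle\,
\frac{k_{C'}k_\beta\,\gamma^{-\kappa_{C'}-m\beta}}{q_{C'}(\lambda)} .
\end{multline}
\end{lem}

\pf
For a chain $C$ of length $n$, let $\tilde s_i(y)=s_iy+n_i\alpha_i$ be the
reflection in the hyperplane $y(\check\alpha_i)=n_i$. Put
$y_i=\tilde s_{i+1}\cdots\tilde s_n(0)$. Then $y_n=0$, $y_0=\kappa_C$, and
$$
y_{i-1}=y_i+c_i\alpha_i,\qquad c_i=n_i-y_i(\check\alpha_i).
$$
The $\alpha_i$ are linearly independent. Together with $\kappa_C$ they
therefore determine the $c_i$, the $y_i$ and the $n_i$. This proves the first
assertion. Also $\kappa_C\ne0$ if $C$ is not empty, because the last $c_i$ is
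positive. Summing the differences
$\omega(\lambda+y_{i-1})-\omega(\lambda+y_i)$ we obtain
$$
\omega(\lambda+\kappa_C)-\omega(\lambda)
=\sum_i c_i\langle\alpha_i,\alpha_i\rangle(\lambda(\check\alpha_i)+n_i).
$$
The $i$-th summand cancels one factor of $q_C$. So the left side of
(\ref{recursion}) is a sum over the chains $C'$ of length $r$ and the entries
$(\alpha,n)$ that can be inserted into $C'$. If $C$ is the resulting chain and
$c$ is the number $c_i$ of the inserted entry, the summand is
\begin{equation} \label{summand}
c\,\langle\alpha,\alpha\rangle\,k_C\,\gamma^{-\kappa_C}/q_{C'}(\lambda).
\end{equation}

Fix $C'=((\alpha_i,n_i))_{i\le r}$. Let $V$ be the span of the $\bar\alpha_i$
and let $t_i=n_i/\xi(\check\alpha_i)$, with $t_0=\infty$ and $t_{r+1}=0$.
Define the folded path
$$
p(t)=\tilde s_1\cdots\tilde s_j(t\xi),\qquad t_{j+1}\le t\le t_j .
$$
It is continuous, $p(0)=\kappa_{C'}$, and $p(t)=t\xi$ for large $t$.

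An entry $(\alpha,n)$ can be inserted exactly when $\bar\alpha\notin V$. Its
time $t=n/\xi(\check\alpha)$ then lies in some interval $(t_{j+1},t_j)$. Write
$s_1\cdots s_j\alpha=\epsilon\beta$ with $\beta>0$ and $\epsilon=\pm1$. Then
$\bar\beta\equiv\epsilon\bar\alpha$ modulo $V$. Hence $\beta\in\Sigma_P$, and
$k_C=k_{C'}k_\beta$ by Lemma \ref{volume}. With
$y=\tilde s_{j+1}\cdots\tilde s_r(0)$ we have $c=(t\xi-y)(\check\alpha)$ and
$\kappa_C=\tilde s_1\cdots\tilde s_j(y+c\alpha)$. Therefore
$$
m=_{def}(p(t)-p(0))(\check\beta)=\epsilon c,\qquad
\kappa_C=\kappa_{C'}+m\beta ,
$$
and $\epsilon$ is the sign of $p'(t)(\check\beta)$.

Conversely, suppose that $\beta\in\Sigma_P$, $\bar\beta\notin V$, $t>0$ and
$(p(t)-p(0))(\check\beta)\in\BB Z$. Reversing the construction gives a unique
insertable entry with time $t$. The irrationality assumption ensures that $t$
is none of the $t_i$.

Thus the sum of (\ref{summand}) over all insertions is
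$$
\sum_{\bar\beta\notin V}\ \sum_{m\ne0} N(\beta,m)\,
m\langle\beta,\beta\rangle\,k_{C'}k_\beta\,
\gamma^{-\kappa_{C'}-m\beta}/q_{C'}(\lambda),
$$
where $N(\beta,m)$ counts with signs the times at which
$(p(t)-p(0))(\check\beta)$ crosses the level $m$. This piecewise linear
function starts at $0$ and tends to $+\infty$. So $N(\beta,m)=1$ for $m>0$ and
$N(\beta,m)=0$ for $m<0$. Since $k_{C'}k_\beta=0$ when $\bar\beta\in V$, we
obtain (\ref{recursion}).

The same argument proves (\ref{recursion}) with all factors $k$ omitted and the
sum restricted to $\bar\beta\notin V$. In that identity the coefficient of
$\gamma^{-\kappa_C}$ on the left is a nonzero rational function, because
$\kappa_C\ne0$ and all the denominators are positive for dominant $\lambda$.
Hence $\kappa_C=\kappa_{C'}+m\beta$ for some chain $C'$ of length $r$, some
$\beta\in\Sigma_P$ and some $m\ge1$. The second assertion follows by induction.
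\qed

Below, $\gamma^{-\lambda}$ denotes any local branch of the exponential function
with differential $-\lambda$.

\begin{thm} \label{series}
Suppose that no $\lambda(\check\alpha)$, $\alpha\in\Sigma_P$, is a negative
integer. Then (\ref{psi}) converges absolutely on $T_P^+$, does not depend on
$\xi$, and satisfies
$$
D_z\bigl(\gamma^{-\lambda}\psi(\gamma,\lambda)\bigr)
=z(-\lambda)\,\gamma^{-\lambda}\psi(\gamma,\lambda),\qquad z\in S(\g t)^W .
$$
For generic $\lambda$ it is the only power series in the $\gamma^{-\alpha}$,
$\alpha>0$, with constant term $1$ and this property.
\end{thm}

\pf
By Lemma \ref{folding}, the series is dominated, locally uniformly in
$\lambda$, by a multiple of
$\prod_{\alpha\in\Sigma_P}(1-|\gamma^{-\alpha}|)^{-1}$. It therefore converges
on the connected region $|\gamma^\alpha|>1$, $\alpha\in\Sigma_P$, of the
complex torus. Equations (\ref{casimir}) and (\ref{recursion}) give the
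assertion for $z=\omega$.

Suppose that $\omega(\lambda+\kappa)\ne\omega(\lambda)$ for all nonzero
$\kappa$ in the root lattice. Then the equation for $D_\omega$ determines a
power series from its constant term. This gives uniqueness and independence of
$\xi$. By Proposition \ref{equations}, $D_z(\gamma^{-\lambda}\psi)$ solves the
same equation and has leading coefficient $z(-\lambda)$. So it equals
$z(-\lambda)\gamma^{-\lambda}\psi$. Analytic continuation in $\gamma$ and
$\lambda$ completes the proof.
\qed

By Lemma \ref{volume}, $(\psi c)_M=\sum_{L\supset M}\psi_M^L\,c_L$ for
$c\in R$, where
\begin{equation} \label{psiL}
\psi_M^L(\gamma,\lambda)=
\sum_{C}\vol(\bar\alpha_1,\dots,\bar\alpha_r)\,
\frac{\gamma^{-\kappa_C}}{q_C(\lambda)}
\end{equation}
and $C$ runs over the chains whose $\bar\alpha_i$ span
$\g a_M\cap\g a_L^\perp$. Up to the sign of $\lambda$, the scalar functions
$\gamma^{-\lambda}\psi_M^L$ are the standard solutions of \cite{H3}.

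\section{The Inversion Formula for $J(\gamma,f)$} \label{statement}

We first recall Fourier inversion for ordinary orbital integrals on $M$. We use
the form given in Theorem 4.1 of \cite{A4}; the kernel is computed in \cite{He}
and \cite{Bo}. There is a measure space ${\mathcal T}(M)$ of virtual tempered
characters $\tau$, each with an infinitesimal character
$\lambda_\tau\in\g t^*/W_M$, such that
\begin{equation} \label{ordinary}
\Delta^M(\gamma)\int_{T\backslash M}g(m^{-1}\gamma m)\,dm
=\int_{{\mathcal T}(M)}I^M(\gamma,\tau)\,\tau(g)\,d\tau
\end{equation}
for all Schwartz functions $g$ on $M$ and $M$-regular $\gamma\in T$. The kernel
is smooth in $\gamma$, and
$$
\partial(p)I^M(\cdot,\tau)=p(-\lambda_\tau)I^M(\cdot,\tau),
\qquad p\in S(\g t)^{W_M}.
$$
Each of its derivatives in $\gamma$ is bounded by a power of
$1+|\lambda_\tau|$ times a locally bounded function of $\gamma$.

For every $d$, the integral $\int(1+|\lambda_\tau|)^d|\tau(g)|\,d\tau$ is a
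continuous seminorm on the Schwartz space. By truncation, there is therefore a
number $A=A(d)$ with the following property. If the two-sided derivatives of a
smooth function $g$ of order at most $A$ are $O(e^{-A|m|})$, then this integral
is finite and (\ref{ordinary}) holds.

For $\nu\in\g a_M^*$ put
$I^M(\gamma,\tau_\nu)=e^{-\nu(H_M(\gamma))}I^M(\gamma,\tau)$. By the
differential equations, for small $X$ we have
$$
I^M(\gamma\exp X,\tau_\nu)=\sum_{\mu\in W_M\lambda_\tau+\nu}
d_{\gamma,\mu}(X)\,e^{-\mu(X)}
$$
with polynomials $d_{\gamma,\mu}$. If $\lambda_\tau$ is $M$-regular, these are
constants, and the sum runs over the fixed points of $T$ on the flag variety of
$M$. We multiply each contribution by $\psi$:
\begin{equation} \label{Phi}
\Phi(\gamma,\tau_\nu)=_{def}\sum_{\mu\in W_M\lambda_\tau+\nu}
d_{\gamma,\mu}(-\partial_\lambda)\,\psi(\gamma,\lambda)\big|_{\lambda=\mu}
\ \in R .
\end{equation}
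The scalar functions $\Phi_M^L$ are defined in the same way from
(\ref{psiL}).

Fix $h\in\g a_M$ with $\alpha(h)>0$ for all $\alpha\in\Sigma_P$.

\begin{thm} \label{main}
Let $f\in{\mathcal H}(G)$, and let $\nu=s\langle h,\cdot\rangle$ with $s$
sufficiently large. Then, for all $\gamma\in T_P^+$,
\begin{equation} \label{formula}
J(\gamma,f)=\int_{{\mathcal T}(M)}\Phi(\gamma,\tau_\nu)\,\Theta(\tau_\nu,f)\,d\tau .
\end{equation}
In particular,
$$
J_M(\gamma,f)=\sum_{L\supset M}\int_{{\mathcal T}(M)}
\Phi_M^L(\gamma,\tau_\nu)\,\Theta(\tau_\nu,f)_L\,d\tau .
$$
The integrals converge absolutely. They extend only over those $\tau$ whose
induced constituents contain one of the finitely many $K$-types on which $f$
acts, and for these $\tau$ neither factor has a pole.
\end{thm}

We call such $\tau$ {\em relevant}, and use the same word for irreducible
tempered representations of $M$. By a theorem of Harish-Chandra, the tempered
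representations containing a given $K$-type have infinitesimal characters with
bounded real part. So for large $s$ and all relevant $\tau$, the set
$W_M\lambda_\tau+\nu$ lies in the convex $W_M$-invariant region
$$
\re\lambda(\check\alpha)\ge0,\qquad\alpha\in\Sigma_P .
$$
On this region every derivative of $\psi(\gamma e^{th},\lambda)-1$ in $\lambda$
is $O(e^{-\epsilon t})$ for $t\ge0$ and some $\epsilon>0$. The bound is uniform
in $\lambda$ and locally uniform in $\gamma$.

We will need two properties of $\Phi$. Write $\lambda=\lambda_\tau+\nu$.
First, differentiating Theorem \ref{series} in the spectral parameter gives
\begin{equation} \label{Phieq}
D_z\Phi(\cdot,\tau_\nu)=z(-\lambda)\Phi(\cdot,\tau_\nu).
\end{equation}
Second, let $u_1=1,u_2,\dots$ be a basis of $S(\g t)$ over $S(\g t)^{W_M}$, and
write $\psi(\gamma,\mu)=\sum\psi_i(\gamma,\mu)u_i(-\mu)$ with $\psi_i$
holomorphic and $W_M$-invariant in $\mu$. Then
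$\Phi=\sum\psi_i(\gamma,\lambda)\,\partial(u_i)I^M$. Each $\psi_i$ is a
combination of divided differences of $\psi$ with polynomial coefficients.
These differences are bounded by derivatives of $\psi$ on the convex hull of
$W_M\lambda$. Since
$I^M(\gamma e^{th},\tau_\nu)=e^{-t\lambda(h)}I^M(\gamma,\tau_\nu)$, we get
\begin{equation} \label{Phibound}
e^{t\lambda(h)}\Phi(\gamma e^{th},\tau_\nu)=I^M(\gamma,\tau_\nu)
+O\bigl(e^{-\epsilon t}(1+|\lambda_\tau|)^d\bigr),\qquad t\ge0,
\end{equation}
locally uniformly in $\gamma\in T_P^+$, with $d$ independent of $s$ and
$\gamma$.

\section{General Properties of the Functions $f_S$}

In this section we place $f$ in a family $f_S$ and study the family at
infinity. Theorem \ref{main} is proved at the end. If $M=G$ the theorem is
(\ref{ordinary}), so we assume that $M\ne G$. From now on, in this section,
$C$ and $\epsilon$ denote positive constants which may change from line to
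line.

\separate

Let $P_0=M_0N_0\subset P$ be a minimal parabolic subgroup with $M_0\subset M$
stable under the Cartan involution, and let $\g a_0=\g a_{M_0}$. Put
$\g h=i\g b\oplus\g a_0$, where $\g b$ is the Lie algebra of a maximal torus of
$K\cap M_0$. This is a Euclidean space. We identify its complexification with
$\g t$ by an element of the complexification of $M$; this fixes $h$. The
stabilizer of $h$ in $W$ is $W_M$. For $S\in\g h$ let
$$
e_S(\lambda)=\frac1{|W_M|}\sum_{w\in W}e^{\lambda(wS)},\qquad
e_S^M(\lambda)=\frac1{|W_M|}\sum_{w\in W_M}e^{\lambda(wS)} .
$$
For large $s$ and $\lambda=\lambda_\tau+\nu$ we have
\begin{equation} \label{elimit}
e^{-t\lambda(h)}e_{S+th}(\lambda)=e_S^M(\lambda)+O(e^{-\epsilon t}),
\end{equation}
uniformly in relevant $\tau$ and locally uniformly in $S$.

Suppose that $f$ is supported in $|x|\le b$. Arthur's multiplier theorem
(\cite{A2}, Theorem III.4.2) gives a function $f_S\in{\mathcal H}(G)$,
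supported in $|x|\le b+|S|$, such that $\pi(f_S)=e_S(\lambda_\pi)\pi(f)$ for
every irreducible admissible $\pi$ with infinitesimal character $\lambda_\pi$.
Its $K$-types are among those of $f$.

Let $a_0$ be a bound for $|\re\lambda_\pi|$ on the tempered $\pi$ with
$\pi(f)\ne0$. The Plancherel formula and Sobolev's inequality show that
$f_S(x)$ is smooth in $(x,S)$. They also show that each of its derivatives,
two-sided invariant in $x$ and with constant coefficients in $S$, is
$O(e^{a_0|S|})$. Since $\pi(zf)=z(-\lambda_\pi)\pi(f)$, we have
\begin{equation} \label{wave}
zf_S=z(-\partial_S)f_S,\qquad z\in S(\g t)^W .
\end{equation}

We need a finer bound on the support. Define $\bar H(x)\in\g a_0$ by
$x\in\bar N_0\exp(\bar H(x))K$. Then $|\bar H(x)|\le|x|$.

\begin{lem} \label{support}
Let $k,k'\in K$ and $\eta\in\g a_0$. If $f_S(k'xk)\ne0$, then
$$
\langle\eta,\bar H(x)\rangle\le b|\eta|+\max_{w\in W}\langle w\eta,S\rangle .
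$$
\end{lem}

\pf
Let $\ell(x)=\langle\eta,\bar H(x)\rangle$, and let $Z$ be the support of
$(x,S)\mapsto f_S(k'xk)$. On $Z$ we have $\ell(x)\le|\eta|(b+|S|)$. Suppose
that the inequality fails at $(x_0,S_0)\in Z$. Then $S_0\ne0$, and we can
choose $\beta$ with
$$
\max_w\langle w\eta,S_0\rangle<\beta<\ell(x_0)-b|\eta| .
$$
For $n\ge1$ consider the $C^1$ function
$$
\chi_n(S)=\beta\langle S,S_0\rangle/|S_0|^2+n\operatorname{dist}(S,[0,S_0])^2 .
$$
The function $\ell(x)-\chi_n(S)$ attains its maximum on $Z$ at some point
$(x_n,S_n)$. This maximum is at least $\ell(x_0)-\beta>b|\eta|$. As
$n\to\infty$, the points $S_n$ therefore approach the segment $[0,S_0]$ and
stay away from $0$. For large $n$ we get $\langle S_n,S_0\rangle>0$, so the
gradient $\zeta$ of $\chi_n$ at $S_n$ satisfies
$\langle\zeta,S_0\rangle\ge\beta$. Hence $\zeta\notin W\eta$, and some
homogeneous invariant $z$ has $z(\eta)\ne z(\zeta)$.

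In the left trivialization of $T^*G$, the covector $d\ell$ is everywhere
$K$-conjugate to $\eta$. So the principal symbol of $z-z(-\partial_S)$ at the
covector $d(\ell-\chi_n)(x_n,S_n)$ is $z(\eta)-z(\zeta)\ne0$. This operator has
analytic coefficients. By (\ref{wave}) it kills $f_S(k'xk)$, which vanishes on
one side of a noncharacteristic $C^1$ hypersurface through $(x_n,S_n)$.
Holmgren's theorem (\cite{Ho}, Section 8.6) shows that $(x_n,S_n)\notin Z$,
a contradiction.
\qed

For $t\ge0$, $S\in\g h$ and $x,y\in G$ we put
$$
F(t,S;x,y)=e^{t\rho_P(h)}f_{S+th}(xe^{th}y),\qquad \varrho=1+|S|+|x|+|y| .
$$
Let ${\mathcal D}$ be the algebra of differential operators which are left
invariant in $x$, right invariant in $y$, and have constant coefficients
in $S$.

\begin{prop} \label{limit}
For each $D\in{\mathcal D}$ there is a $C$ such that
$$
|DF|\le Ce^{C\varrho},\qquad |\partial_tDF|\le Ce^{-\epsilon t+C\varrho}.
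$$
Hence $\phi_S(x,y)=\lim_{t\to\infty}F(t,S;x,y)$ exists locally uniformly, is
smooth, and obeys the first bound. For $m\in M$, $n\in N$ and
$\bar n\in\bar N$ it satisfies $\phi_S(xmn,\bar ny)=\phi_S(x,my)$.
\end{prop}

\pf
We say that a function $E(t,S;x,y)$ has {\em exponent} $a$ if for each
$D\in{\mathcal D}$ there is a $C$ with $|DE|\le Ce^{at+C\varrho}$. The function
$F$ has exponent $\rho_P(h)+a_0|h|$. So do its derivatives in $t$, because
$\partial_tF\in{\mathcal D}F$.

Write
\begin{equation} \label{polynomial}
\prod_{h'\in Wh}(Y-h')=\sum_j z_jY^j,\qquad z_j\in S(\g t)^W,
\end{equation}
so that $\sum z_jh^j=0$ in $S(\g t)$. By the definition of the Harish-Chandra
homomorphism, the element $\sum z_j(h+\rho_P(h))^j$ of ${\mathcal U}(\g g)$
lies in $\bar{\g n}\,{\mathcal U}(\g g)$. Apply it to $g\mapsto f_S(xgy)$ at
$g=e^{th}$, and move the factor from $\bar{\g n}$ to the left of $e^{th}$.
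Using (\ref{wave}) and replacing $S$ by $S+th$, we get
\begin{equation} \label{transport}
\partial_t\prod_{h'\ne h}L_{h'}F=\sum_i e^{-\epsilon_it}D_iF,\qquad
L_{h'}=\partial_t+\partial_S(h'-h),
\end{equation}
with $D_i\in{\mathcal D}$ and $\epsilon_i>0$. Let $\epsilon=\min\epsilon_i$.

Let $E$ be any constant coefficient derivative of $F$ in $(t,S)$, and let
$h'\ne h$. We claim that if $L_{h'}E$ has exponent $a\in\BB R$, then so does
$E$. Follow the flow of $L_{h'}$ from $(t,S;x,y)$ for a time $u\in[0,t]$. If
the point reached lies in the support of $F$, then
$$
(t+u)|h|\le b+\varrho+|th+uh'| .
$$
On the other hand, $|th+uh'|^2=(t+u)^2|h|^2-tu|h-h'|^2$, and so
$$
(t+u)|h|-|th+uh'|\ge u\,|h-h'|^2/(4|h|).
$$
Thus there is a $C_1$ such that, if $t\ge C_1\varrho$, the point reached at
time $C_1\varrho$ is outside the support. Integrating $L_{h'}DE$ along this
segment gives the required bound for $DE$. If $t\le C_1\varrho$, the bound
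follows from the fact that $E$ has some exponent. This proves the claim.

Suppose that $F$ has exponent $a\ge0$. Integrating (\ref{transport}) from $t=0$
shows that $\prod L_{h'}F$ has exponent $\max(a-\epsilon/2,0)$. By the claim,
so does $F$. After finitely many steps, $F$ has exponent $0$. Then
(\ref{transport}) and the claim show that $\partial_tF$ has exponent
$-\epsilon$. The last assertion holds because $e^{th}$ commutes with $m$, while
$e^{-th}ne^{th}$ and $e^{th}\bar ne^{-th}$ tend to $1$.
\qed

\begin{lem} \label{compact}
Let $m\in M$, $u\in N$ and $k,k'\in K$. If $F(t,S;k'm,uk)\ne0$ for some
$t\ge0$, then
$$
\epsilon(|m|+|u|)\le C(1+|S|)-\langle h,H_M(m)\rangle ,
$$
with constants independent of $t$. In particular this holds if
$\phi_S(k'm,uk)\ne0$.
\end{lem}

\pf
Write $u\in\bar Nm_uK$ with $m_u\in M$, and
$mm_u\in(K\cap M)e^X(K\cap M)$ with $X\in\g a_0$ dominant for $M$. Then
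$k'me^{th}uk\in K\bar Ne^{th+X}K$. If $\eta\in\g a_0$ is dominant for $G$, then
$\max_w\langle w\eta,h\rangle=\langle\eta,h\rangle$. So Lemma \ref{support}
gives
$$
\pi(X)=_{def}\max\{\langle\eta,X\rangle;\ \eta\text{ dominant},\ |\eta|\le1\}
\le b+|S| .
$$

Suppose that $Y\ne0$ is $M$-dominant and $\pi(Y)=0$. Then $-Y$ is a nonnegative
combination of simple roots of $\g a_0$. They cannot all belong to $M$, since
that would give $\langle Y,Y\rangle\le0$. Hence $\langle h,Y\rangle<0$.
By homogeneity and compactness it follows that
$$
\epsilon|X|+\langle h,X\rangle\le C\pi(X)
$$
on the $M$-dominant cone. Now
$\langle h,X\rangle=\langle h,H_M(m)\rangle+\langle h,H_{\bar P}(u)\rangle$,
and $|m|\le|X|+|m_u|\le|X|+|u|$. It remains to apply the standard estimate
$\langle h,H_{\bar P}(u)\rangle\ge\epsilon|u|-C$ for $u\in N$.
\qed

We define an $R$-valued function on $M$ by
$$
g_S(m)=\delta(m)^{1/2}\int_K\int_N\phi_S(k^{-1}m,uk)\,v(u)\,du\,dk .
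$$
By Proposition \ref{limit} and Lemma \ref{compact}, each derivative of $g_S$
grows at most exponentially, at a rate independent of $S$. On its support,
$e^{\nu(H_M(m))}=O(e^{-s\epsilon|m|})$. Fix $d$ large enough for
(\ref{Phibound}) and for the bound on $I^M$. We take $s$ so large that
$e^{\nu\circ H_M}g_S$ satisfies the condition stated after (\ref{ordinary}),
for all $S$.

\begin{prop} \label{spectral}
For large $s$ and every irreducible tempered representation $\sigma$ of $M$,
the weighted character is regular at $\sigma_\nu$, and
$$
\tr\sigma_\nu(g_S)=e_S^M(\lambda_\sigma+\nu)\,\Theta(\sigma_\nu,f).
$$
\end{prop}

\pf
Let $\lambda=\lambda_\sigma+\nu$. For a $K$-finite vector $\varphi$ of the
induced space, let $\varphi_\Lambda$ be its extension to $G$ as an element of
${\mathcal I}_P(\sigma_{\nu+\Lambda})$. Define
\begin{multline*}
\bigl(B_Q(\Lambda)\varphi\bigr)(k')
=\int_G\phi_S(k'^{-1},y)\,e^{-\Lambda(H_Q(y))}\varphi_\Lambda(y)\,dy\\
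=\int_K\int_M\int_N\phi_S(k'^{-1}m,uk)\,v_Q(\Lambda,u)\,
\delta(m)^{1/2}\sigma_\nu(m)\varphi(k)\,du\,dm\,dk .
\end{multline*}
For large $s$ this converges absolutely, by Lemma \ref{compact}. The operator
$B_Q(\Lambda)$ involves only the $K$-types on which $f$ acts. Integrating its
kernel over the diagonal shows that the family $\tr B_Q(\Lambda)$ has class
$\tr\sigma_\nu(g_S)$. If $\sigma$ is not relevant, both sides of the asserted
identity vanish. So we assume that it is relevant.

Put $\Lambda=0$ and replace $\phi_S$ by $F(t,S;\cdot,\cdot)$ in the triple
integral. After the substitution $m\mapsto me^{-th}$ the operator becomes
$$
e^{-t\lambda(h)}{\mathcal I}_P(\sigma_\nu,f_{S+th})
=e^{-t\lambda(h)}e_{S+th}(\lambda)\,{\mathcal I}_P(\sigma_\nu,f).
$$
Dominated convergence and (\ref{elimit}) give
$B_Q(0)=e_S^M(\lambda)\,{\mathcal I}_P(\sigma_\nu,f)$.

The function $\phi_S(k'^{-1},y)$ is left $\bar N$-invariant in $y$. In the
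integral over $G$ we may therefore integrate first over
$\bar N=(\bar N\cap N_Q)(\bar N\cap\bar N_Q)$. The first factor leaves $H_Q$
unchanged and produces $A_{Q|P}(\sigma_{\nu+\Lambda})$. Multiplication by
$e^{-\Lambda\circ H_Q}$ carries ${\mathcal I}_Q(\sigma_{\nu+\Lambda})$ to
${\mathcal I}_Q(\sigma_\nu)$ and is the identity on $K$. The second factor then
produces $A_{\bar P|Q}(\sigma_\nu)$. Hence
$$
B_Q(\Lambda)=B\,A_{\bar P|Q}(\sigma_\nu)A_{Q|P}(\sigma_{\nu+\Lambda})
$$
for an operator $B$ independent of $\Lambda$. Wherever $A_{Q|P}(\sigma_\nu)$ is
invertible on the $K$-types in question, we conclude that
$$
B_Q(\Lambda)=e_S^M(\lambda)\,{\mathcal I}_P(\sigma_\nu,f)\,
A_{Q|P}(\sigma_\nu)^{-1}A_{Q|P}(\sigma_{\nu+\Lambda}).
$$
Taking traces gives the identity. The argument applies to generic points in a
complex neighborhood of $\nu$, and $\tr\sigma_\nu(g_S)$ is holomorphic there.
The case $S=0$ thus shows that $\Theta$ is regular, and the identity holds
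throughout the neighborhood.
\qed

In particular, $\Theta(\tau_\nu,f)=\tau(e^{\nu\circ H_M}g_0)$. Therefore
\begin{equation} \label{integrable}
\int_{{\mathcal T}(M)}(1+|\lambda_\tau|)^d\,|\Theta(\tau_\nu,f)|\,d\tau<\infty ,
\end{equation}
and the integral (\ref{formula}) converges absolutely.

\begin{prop} \label{geometric}
Locally uniformly in $(\gamma,S)\in T_P^+\times\g h$,
$$
\lim_{t\to\infty}J(\gamma e^{th},f_{S+th})
=\int_{{\mathcal T}(M)}I^M(\gamma,\tau_\nu)\,e_S^M(\lambda_\tau+\nu)\,
\Theta(\tau_\nu,f)\,d\tau .
$$
\end{prop}

\pf
In the definition of $J$ write $x=mnk$ and $\gamma'=m^{-1}\gamma m$. Make the
change of variables $n^{-1}\gamma'e^{th}n=\gamma'e^{th}u$ on $N$, and denote
its inverse by $n=n_t(\gamma',u)$. Its Jacobian is
$\Delta^G/(\Delta^M\delta^{1/2})$, evaluated at $\gamma e^{th}$. Thus
$J(\gamma e^{th},f_{S+th})$ equals
$$
\Delta^M(\gamma)\delta(\gamma)^{1/2}\int_{T\backslash M}\int_K\int_N
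F(t,S;k^{-1}\gamma',uk)\,v(n_t(\gamma',u))\,du\,dk\,dm .
$$
Since $H_M(\gamma')=H_M(\gamma)$, Lemma \ref{compact} confines $\gamma'$ and
$u$ to compact sets independent of $t$. As $\gamma$ is regular, $m$ stays in a
compact subset of $T\backslash M$. On these sets $n_t(\gamma',u)\to u$
uniformly, because $\Ad(\gamma'e^{th})^{-1}\to0$ on the Lie algebra of $N$.
So the limit is
$\Delta^M(\gamma)\int_{T\backslash M}g_S(m^{-1}\gamma m)\,dm$. Now apply
(\ref{ordinary}) to $e^{\nu\circ H_M}g_S$ and use Proposition \ref{spectral}.
\qed

\separate

\noindent{\bf Proof of Theorem \ref{main}.}
Consider the continuous $R$-valued function
$$
E(\gamma,S)=J(\gamma,f_S)-\int_{{\mathcal T}(M)}
\Phi(\gamma,\tau_\nu)\,e_S(\lambda_\tau+\nu)\,\Theta(\tau_\nu,f)\,d\tau
$$
on $T_P^+\times\g h$. Proposition \ref{equations} and equations (\ref{Phieq})
and (\ref{wave}) give $D_zE=z(-\partial_S)E$ in the sense of distributions.
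By (\ref{Phibound}), (\ref{elimit}), (\ref{integrable}) and Proposition
\ref{geometric}, $E(\gamma e^{th},S+th)\to0$ locally uniformly. Since $E$ is
$W$-invariant in $S$, it follows that
\begin{equation} \label{decay}
\lim_{t\to\infty}E(\gamma e^{th},S+th')=0\qquad\text{for every } h'\in Wh,
\end{equation}
again locally uniformly.

Suppose that $E$ takes values in $R_+^j$, where $R_+^0=R$. Let $\bar E$ be its
image in $R_+^j/R_+^{j+1}$. Then $\partial(z)\bar E=z(-\partial_S)\bar E$, and
(\ref{polynomial}) gives
$$
\prod_{h'\in Wh}\bigl(\partial(h)+\partial_S(h')\bigr)\bar E
=\partial\Bigl(\sum_i z_ih^i\Bigr)\bar E=0 .
$$
Each factor is a real vector field whose forward flow preserves
$T_P^+\times\g h$. Omit one factor and apply the others to $\bar E$. The
resulting distribution is invariant under the flow of the omitted factor.
By (\ref{decay}), its translates along this flow tend to zero. So it is zero.
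Removing the factors one at a time, we get $\bar E=0$.

Since $R_+$ is nilpotent, $E=0$. At $S=0$ the multiplier $e_S$ is a nonzero
constant, and we obtain (\ref{formula}).
\qed

\section{The Split Cartan Case}

In this section we write out the formula when $G$ is split, $P$ is a Borel
subgroup and $M=T$.

\separate

Here ${\mathcal T}(M)$ is the group of unitary characters of $T$, with the dual
measure, and $I^M(\gamma,\chi)=\chi(\gamma)^{-1}$. There is only one fixed
point, so Theorem \ref{main} reads
$$
J(\gamma,f)=\int_{\hat T}\chi_\nu(\gamma)^{-1}\,\psi(\gamma,d\chi+\nu)\,
\Theta(\chi_\nu,f)\,d\chi .
$$
The same formula holds for a Borel subgroup of any quasisplit group, and in
particular for all complex groups.

Now let $G$ be split and $f$ be $K$-biinvariant. Let $\hat f(\lambda)$ be the
eigenvalue of $f$ on the $K$-fixed vector of the spherical principal series
with parameter $\lambda$. By the Gindikin-Karpelevich formula, $A_{Q|P}$ acts
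on this vector by a constant multiple of
$$
\prod_{\alpha\in\Sigma_P\setminus\Sigma_Q}c(\lambda(\check\alpha)),\qquad
c(s)=\frac{\Gamma(s/2)}{\Gamma((s+1)/2)} .
$$
The family equal to $0$ if $\alpha\in\Sigma_Q$ and to $\Lambda(\check\alpha)$
otherwise has class $-k_\alpha$, and $k_\alpha^2=0$. So the weighted character
is
$$
\hat f(\lambda)\prod_{\alpha\in\Sigma_P}
\bigl(1+k_\alpha\,\vartheta(\lambda(\check\alpha))\bigr),\qquad
\vartheta(s)=-\frac{c'(s)}{c(s)}=\sum_{n\ge0}\frac{(-1)^n}{s+n}.
$$
Neither this product nor $\psi$ has a pole when $\re\lambda$ lies in the open
chamber, and $\hat f$ is a Paley-Wiener function. We can therefore move the
contour and obtain the following result.

\begin{cor}
Let $G$ be split, let $f\in C_c^\infty(K\backslash G/K)$, and let
$\gamma\in T_P^+$. For every $\nu$ in the open positive chamber,
\begin{multline*}
J_T(\gamma,f)=\int_{\nu+i\g a_T^*}\hat f(\lambda)\,e^{-\lambda(H_T(\gamma))}\\
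\times\sum_{C,B}\vol(C,B)\,\frac{\gamma^{-\kappa_C}}{q_C(\lambda)}
\prod_{\beta\in B}\vartheta(\lambda(\check\beta))\,d\lambda .
\end{multline*}
The sum runs over the chains $C$ and subsets $B\subset\Sigma_P$ whose coroots
together form a basis of the span of all coroots, and $\vol(C,B)$ is the volume
of this basis.
\end{cor}

For example, let $G=SL(2,\BB R)$, $f(x)=f_1(\tr x^tx)$ and
$\gamma=\operatorname{diag}(a,a^{-1})$ with $a>1$. The ordinary orbital
integral is $g(a)=\int_{\BB R}f_1(a^2+a^{-2}+y^2)\,dy$. Using
$1/(s+n)=\int_0^1u^{s+n-1}du$, the corollary becomes
$$
J_T(\gamma,f)=|\check\alpha|\int_0^1 g(a/u)
\Bigl(\frac1{a^2-u}+\frac1{u(1+u)}\Bigr)du .
$$
Put $d=a-a^{-1}$ and $x=a/u-u/a$. The right side is then
$$
|\check\alpha|\int_{x>d}\int_{\BB R}\frac{f_1(2+x^2+y^2)}{d+x}\,dy\,dx
=\frac{|\check\alpha|}2\int_{\BB R}f_1(2+d^2+y^2)
\log\Bigl(1+\frac{y^2}{d^2}\Bigr)dy,
$$
as one sees in polar coordinates. The last integral is what the definition of
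$J_T(\gamma,f)$ gives directly.

\end{document}
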